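\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\hP}{\widehat{P}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\ol}{\overline}
\newcommand{\spt}{\operatorname{spt}}
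\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}

\title[Infinitely many minimal hypersurfaces in singular manifolds]{Infinitely many minimal hypersurfaces in manifolds with edges, corners and conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of Yau's conjecture in a class of singular spaces. Let $M$ be a compact Riemannian manifold of dimension at least three, which may have convex polyhedral edges and corners, and isolated conical singularities whose links have positive Ricci curvature. We show that $M$ contains infinitely many free boundary minimal hypersurfaces. The metric is arbitrary, and the dihedral angles may take any values in $(0,\pi)$. In particular, a question that Mazurowski and Wang asked about generic locally wedge-shaped manifolds has a positive answer for all of them. The proof rests on a strong maximum principle at the singular points of $M$, and on a min-max scheme which needs no smoothness of the hypersurfaces at those points.
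\end{abstract}

\maketitle

\section{Introduction}

Once a space is known to contain a minimal hypersurface, one wants to know how many it contains. For smooth closed manifolds, Yau \cite{Yau} predicted infinitely many. This paper is about the same question in spaces with edges, corners and cone points.

\subsection{Closed minimal hypersurfaces}
The min-max theory of Almgren, Pitts \cite{Pi} and Schoen--Simon \cite{SS} produces one minimal hypersurface in every closed manifold $M^{n+1}$. Suppose that $3\le n+1\le 7$. Marques and Neves \cite{MN} found infinitely many when any two minimal hypersurfaces intersect, by playing the sublinear growth of the volume spectrum \cite{Gro,Gu} against a counting argument. Generic metrics were treated by Irie--Marques--Neves \cite{IMN}, and Song \cite{So} proved Yau's conjecture for all metrics. For generic metrics in higher dimensions, see Y.~Li \cite{YL}.

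\subsection{Free boundary minimal hypersurfaces}
When $M$ has smooth boundary, one looks for minimal hypersurfaces whose boundary meets $\bd M$ orthogonally (FBMHs). Existence is due to Li--Zhou \cite{LZ} for $n+1\le7$, and to Bellettini--Li--Parise--Sarnataro \cite{BLPS} in general. For $n+1\le 7$, infinitely many were found by Guang--Li--Wang--Zhou \cite{GLWZ} for generic metrics and by Z.~Wang \cite{Wa} for all metrics.

\subsection{Singular ambient spaces}
Edelen and Li \cite{EL} proved an Allard-type theorem in locally polyhedral domains. Mazurowski and T.~Wang \cite{MW} then constructed one FBMH in every locally wedge-shaped manifold of dimension $3\le n+1\le 6$ whose wedge angles are acute, or are right angles subject to a compatibility condition. They asked whether a generic such manifold contains infinitely many. They also asked whether min-max theory can be carried out in the presence of corners or conical singularities. The equivariant theorem of X.~Li and T.~Wang \cite{LW} gives infinitely many minimal hypersurfaces in certain orbit spaces, where a smooth manifold is available upstairs.

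There are two obstacles in general. First, the counting in \cite{MN,So} needs the components of a min-max hypersurface to be separated from each other. Components which are disjoint in the smooth part of $M$ might still meet along an edge or at a vertex. Second, Song's construction foliates a collar of a minimal hypersurface by means of the implicit function theorem. This is not available for a hypersurface that passes through a corner in an unknown way.

\subsection{Main results}
A \emph{locally polyhedral manifold with cone points} is a compact space which is modeled on convex polyhedral cones, except at finitely many points where it is asymptotic to a cone over a closed manifold of positive Ricci curvature (Definition \ref{Def: space}). The boundary and the set of cone points may be empty. We write $M^\circ$ for the union of the interior and the open faces.

\begin{theorem}\label{Thm: main}
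Let $M^{n+1}$ be a locally polyhedral manifold with cone points, where $n+1\ge3$. Then $M$ contains infinitely many distinct compact connected sets $\Sigma$ with the following properties.
\begin{itemize}
\item[(i)] $\Sigma$ is the closure of a smooth, connected, almost properly embedded FBMH $\reg\Sigma\subset M^\circ$ of finite area. The set $(\Sigma\cap M^\circ)\setminus\reg\Sigma$ has Hausdorff dimension at most $n-7$, and is empty if $n+1\le7$.
\item[(ii)] $\Sigma$ is stationary for all vector fields which are tangent to the faces and vanish near the cone points. An integer multiple of $\Sigma$ is almost minimizing in small annuli around every point of $M$, singular or not.
\end{itemize}
\end{theorem}

The theorem applies to every convex polytope, to every Riemannian manifold with corners, and to every closed space with isolated singularities modeled on Ricci-flat cones. Together with the regularity theorem of \cite{MW}, it answers the question about infinitely many FBMHs in the class where it was asked, without genericity.

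\begin{corollary}\label{Cor: wedge}
Every locally wedge-shaped manifold satisfying the hypotheses of \cite[Theorem 1.1]{MW} contains infinitely many connected, almost properly embedded FBMHs which are $C^{2,\alpha}$ up to the edge.
\end{corollary}

The first obstacle is removed by the following strong maximum principle, which is part of Theorem \ref{Thm: separation}. For singular minimal hypersurfaces in a smooth manifold, the corresponding statement is due to Ilmanen \cite{Il}.

\begin{theorem}\label{Thm: intro separation}
Let $V$ be a varifold in $M$ which has no atoms and is almost minimizing in small annuli. Then distinct components of the regular part of $V$ have disjoint closures in $M$.
\end{theorem}

\subsection{Further directions}
We make no claim about the smoothness of $\Sigma$ at corners, at cone points, or at edges other than those in Corollary \ref{Cor: wedge}. We also do not settle the questions in \cite{MW} about density and about hypersurfaces with non-empty edge. The convexity of the corners and the curvature condition on the links are what make our maximum principle work. We do not know whether Theorem \ref{Thm: main} holds without them.

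\subsection{Outline}
Section \ref{Sec: preliminary} introduces weakly minimal sets, a free boundary version of a notion of White \cite{Wh}. Their maximum principle is proved in Appendix \ref{Sec: maximum principle}. There we minimize the distance between two such sets in a metric $w^{-2}g$, with $w$ vanishing near the singular set. This conformal metric comes from the study of substatic manifolds by Brendle \cite{Br} and Borghini--Fogagnolo \cite{BF}. The use of a barrier which blows up on the contact set is in the spirit of \cite{Il}; see also \cite{CM}. Section \ref{Sec: amv} proves Theorem \ref{Thm: intro separation}. Edges are the borderline case, and need a slicing argument modeled on \cite{SS}.

From Section \ref{Sec: min-max} on, we assume that Theorem \ref{Thm: main} fails. Following Song, we cut $M$ down to a core and attach cylinders to its boundary. In the cylinders, however, we allow only whole horizontal slices. The resulting widths satisfy $\omega_p\le pA+o(p)$, where $A$ is the largest area of a boundary component. We localize Pitts' combinatorial argument for these widths.

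Section \ref{Sec: removal} deals with the second obstacle. In place of foliations we use increasing chains of sets obtained by repeated minimization, as in \cite{ATW}; compare also \cite{CL}. Because perimeter is submodular, such chains can be applied simultaneously to all slices of a sweepout. This removes the min-max limits that involve the cylinders, or that have two components of high multiplicity. It follows that the widths lie in finitely many arithmetic progressions and satisfy $\omega_p>\omega_{p-1}+A$, which contradicts the upper bound.

\section{Preliminaries}\label{Sec: preliminary}

\subsection{The ambient space}
Fix $n\ge2$. A \emph{polyhedral cone} is an intersection of finitely many closed linear half-spaces of $\R^{n+1}$, possibly none, which has non-empty interior.

\begin{definition}\label{Def: space}
A compact connected length space $M$ is a \emph{locally polyhedral manifold with cone points} if there is a finite set $\cC\subset M$ with the following properties.
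\begin{itemize}
\item[(i)] $M\setminus\cC$ has a smooth atlas of charts onto relatively open subsets of polyhedral cones. The distance is induced by a Riemannian metric $g$ which is smooth up to the boundary in these charts.
\item[(ii)] Each point of $\cC$ has a punctured neighborhood $(0,r)\times\Lambda$ on which $g=d\rho^2+\rho^2h+g'$. Here $(\Lambda^n,h)$ is closed and connected, $\Ric_h>0$, and $|g'|+\rho|\nabla g'|+\rho^2|\nabla^2g'|\to0$ as $\rho\to0$.
\end{itemize}
\end{definition}

Every $y\notin\cC$ is the origin of a chart in which $g(0)$ is Euclidean and the cone is $\Omega_0\times\R^k$, where $\Omega_0$ contains no line. We write $x=(x',z)$ and call $\{x'=0\}$ the \emph{stratum} of $y$. The points with $k\ge n$ form a manifold with smooth boundary $M^\circ$, and $\mH^n(M\setminus M^\circ)=0$. The points with $k=n-1$ form the edge $\bd^EM$. At an edge point, $\Omega_0$ is a planar sector of angle $\theta\in(0,\pi)$, and $\ell(x')$ denotes the coordinate along its bisector.

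Open sets are relatively open in $M$. The outward unit normal of a face is $\nu$, and a condition involving $\nu$ is imposed for every face through the point in question. A vector field is \emph{tangential} if it is tangent to all faces. The radial field $x$ of a chart is tangential. As in \cite{LZ}, an \emph{almost properly embedded} FBMH in $M^\circ$ is an embedded minimal hypersurface whose boundary lies in $\bd M$ and which meets $\bd M$ orthogonally there. Its interior may touch $\bd M$.

\subsection{Sets of finite perimeter}
Perimeter is always taken relative to the interior of $M$. A set $E$ has a boundary varifold $|\bd E|$ with weight $\|\bd E\|$, and $P(E;O)=\|\bd E\|(O)$. We write $\ol E$ for the support of $\vol\llcorner E$, and $\bd E=\spt\|\bd E\|$. Recall the submodularity inequality
\begin{equation}\label{Eq: submodular}
P(E\cup F;O)+P(E\cap F;O)\le P(E;O)+P(F;O).
\end{equation}

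A set $F$ is \emph{outward locally minimizing} in an open set $O$ if, for some $\delta>0$, we have $P(F;O)\le P(G;O)$ whenever $G\supset F$, $G\setminus F\subset\subset O$ and $\vol(G\setminus F)<\delta$. It is \emph{inward locally minimizing} if its complement has this property. We omit the word ``locally'' when $\delta=\infty$. A set with both properties is a \emph{local minimizer}. By \eqref{Eq: submodular}, it minimizes among all compactly supported perturbations of small volume. Note that these perturbations need not have small diameter.

\begin{lemma}\label{Lem: sets}
\begin{itemize}
\item[(i)] If $F$ is outward locally minimizing in $O$, and $G\setminus F\subset\subset O$ has small volume, then $P(G\cap F;O)\le P(G;O)$. The dual statement holds for unions with inward locally minimizing sets.
\item[(ii)] If $F$ is inward locally minimizing, then $\vol(F\cap B_r(x))\ge cr^{n+1}$ and $P(F;B_r(x))\le Cr^n$ for $x\in\ol F$ and small $r$. If such sets $F_j$, with a common $\delta$, converge to $F$ in $L^1$, then $F$ is inward locally minimizing and $\ol{F_j}\to\ol F$ locally in the Hausdorff sense.
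\item[(iii)] Let $F_1,F_2$ have disjoint closures in $O$. If $F_1\cup F_2$ is outward locally minimizing in $O$, then so is each $F_i$. The converse holds in every $O'\subset\subset O$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is \eqref{Eq: submodular}. The estimates in (ii) follow from comparison with $F\setminus B_r(x)$ and the isoperimetric inequality. If $G\subset F$ is a competitor, compare $F_j$ with $F_j\cap G$ in a suitable neighborhood of $F\setminus G$. By \eqref{Eq: submodular} this gives $P(F_j\cup G)\le P(G)+o(1)$ there, and hence $P(F)\le P(G)$.

For (iii), a competitor $G\supset F_1$ satisfies $P(G)\ge P(G\cap(F_1\cup F_2))\ge P(F_1)$. Conversely, replace a competitor $G\supset F_1\cup F_2$ by a set of least perimeter between $F_1\cup F_2$ and $G$. This set is inward minimizing away from $\ol{F_1}\cup\ol{F_2}$. If the added volume is small, (ii) confines it to a thin neighborhood of $\ol{F_1}\cup\ol{F_2}$, so it splits into competitors for $F_1$ and $F_2$.
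\end{proof}

\subsection{Weakly minimal sets}
For a smooth function $f$, let $\cL f=(\Delta f)g-\nabla^2f$. For a unit vector $e$, the number $\cL f(e,e)$ is the trace of $\nabla^2f$ on $e^\perp$.

\begin{definition}
A relatively closed set $Z\subset O$ is \emph{weakly minimal} in $O$ if no cone point is an isolated point of $Z$, and no smooth function $f$ has a local maximum on $Z$ at a point $x\notin\cC$ where $\cL f>0$ and $\bd_\nu f<0$.
\end{definition}

Smooth FBMHs are weakly minimal. We call a closed set $T\subset O\setminus\cC$ \emph{small} in either of two cases:
\begin{itemize}
\item $T\subset M^\circ$ and $\dim T\le n-7$, which means $T=\emptyset$ when $n\le6$;
\item in a chart, $T$ is a linear subspace of dimension at most $n-2$ contained in the stratum of the origin.
\end{itemize}
The next four results are proved in Appendix \ref{Sec: maximum principle}. In the statements about sequences, the metric may vary and converge smoothly.

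\begin{lemma}\label{Lem: examples}
Local Hausdorff limits of weakly minimal sets are weakly minimal. If $F$ is inward locally minimizing, then $\ol F$ is weakly minimal. If $F$ is a local minimizer, then so is $\bd F$ weakly minimal.
\end{lemma}

\begin{theorem}[Maximum principle]\label{Thm: maximum principle}
\leavevmode
\begin{itemize}
\item[(i)] A non-empty weakly minimal set $Z$ has $\mH^n(Z\cap M^\circ)>0$.
\item[(ii)] If $T$ is small and $Z$ is weakly minimal in $O\setminus T$, then its closure is weakly minimal in $O$.
\item[(iii)] Let $T$ be a small set or a cone point. If $Z_1,Z_2$ are disjoint and weakly minimal in $O\setminus T$, then their closures in $O$ are disjoint.
\end{itemize}
\end{theorem}

Part (iii) is false along an edge, where only the following remains.

\begin{lemma}\label{Lem: edge}
Let $O$ be a small neighborhood of $y\in\bd^EM$, and let $Z_1,Z_2$ be non-empty and weakly minimal in $O\setminus\bd^EM$.
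\begin{itemize}
\item[(i)] There is a closed ball around $y$, independent of $Z_1$, which does not contain $Z_1$. If $y$ lies in the closure of $Z_1$, then every blow-up limit of $Z_1$ at $y$ has a point off the edge.
\item[(ii)] Suppose $Z_1\cap Z_2=\emptyset$, and let $C_1,C_2$ be their blow-up limits along one sequence of scales. There is $c>0$ such that every path from $C_1$ to $C_2$ which avoids the edge has $\int ds/\ell\ge c$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{Lem: cleaning}
Let $F_j$ be outward locally minimizing in $O$, with $\delta$ depending on $j$. Suppose that $\vol(O\setminus F_j)\to0$, and that $\|\bd F_j\|\to0$ locally in the complement of a finite subset of $O$. Then each compact subset of $O$ is contained in $F_j$ for large $j$.
\end{lemma}

\section{Almost minimizing varifolds near the singular set}\label{Sec: amv}

\subsection{Regularity in the smooth part}

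\begin{definition}\label{Def: amv}
An $n$-varifold $V$ is \emph{almost minimizing} in an open set $B$ if there are sets $E_i$ and numbers $\eps_i,\delta_i\downarrow0$ such that $|\bd E_i|\to V$ in $B$, and there is no finite sequence $E_i=G_0,\dots,G_q$ with
\[
G_k\triangle E_i\subset\subset B,\qquad \vol(G_k\triangle G_{k+1})<\delta_i,\qquad P(G_k;B)\le P(E_i;B)+\delta_i
\]
for all $k$, and $P(G_q;B)<P(E_i;B)-\eps_i$. We call $V$ \emph{admissible} in $O$ if $\|V\|$ has no atoms and $V$ is almost minimizing in all sufficiently small annuli around each point of $O$.
\end{definition}

Boundaries of local minimizers are admissible. An admissible varifold is almost minimizing near every point outside a locally finite set.

We call $V$ \emph{regular} if, in $M^\circ$, it is induced by a smooth almost properly embedded FBMH $\reg V$ with locally constant integer multiplicity, and $\sing V=(\spt\|V\|\cap M^\circ)\setminus\reg V$ is small in $M^\circ$. We use the following known results.

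\begin{theorem}[\cite{Pi,SS,Gru,GLZ,LZ,BLPS}]\label{Thm: known}
\leavevmode
\begin{itemize}
\item[(i)] A varifold which is almost minimizing in $B$ is regular in $B$.
\item[(ii)] The boundary of a local minimizer is regular, properly embedded and stable, and has multiplicity one.
\item[(iii)] Let $F_j$ be local minimizers for smoothly converging metrics, and suppose $|\bd F_j|\to V$. Then $V$ is regular, and the convergence is smooth, with multiplicity, in $M^\circ\setminus\sing V$.
\end{itemize}
\end{theorem}

In the situation of (iii) we call $V$ a \emph{limit of local minimizers}.

\begin{remark}\label{Rem: local}
The preprint \cite{BLPS} is needed only on the faces, and only for $n\ge7$. The regularity theorems of \cite{LZ,MW} are stated for varifolds on the whole manifold, but their proofs are local. They also allow deformations through integral cycles. This makes no difference: such a deformation of $\bd E_i$ consists of boundaries of integer valued functions $u_k$, and passing to $\{u_k\ge1\}$ increases neither mass nor distance.
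\end{remark}

Almost minimizing varifolds are stationary for tangential fields, by the usual flow argument \cite[3.3]{Pi}. So are limits of local minimizers. Testing with radial fields gives the monotonicity formula at each point outside $\cC$, and excludes atoms on $\cC$. In particular, these varifolds have no mass on $M\setminus M^\circ$, and their blow-ups at edge points are cones.

\begin{definition}
A varifold $V$ is \emph{tame} in $O$ if it is regular, has no mass on $M\setminus M^\circ$, and is a limit of local minimizers near each edge point outside a locally finite set $T_V\supset\cC\cap O$.
\end{definition}

\begin{lemma}\label{Lem: tame}
Admissible varifolds are tame. Moreover, if $E_i\to E$ in Definition \ref{Def: amv}, then $1_E$ jumps across an interior point of $\reg V$ exactly when the multiplicity there is odd.
\end{lemma}

\begin{proof}
Let $V$ be almost minimizing in $B$, and let $Q\subset B$ be a small closed ball around an edge point or an interior point. Among the sets that can be reached from $E_i$ by sequences as in Definition \ref{Def: amv} supported in $Q$, choose $F_i$ of least perimeter. It is a local minimizer in the interior of $Q$. As usual, a subsequential limit $V^*$ of $|\bd F_i|$ is almost minimizing in $B$ and agrees with $V$ outside $Q$; see \cite[Proposition 5.2, Steps 1 and 2]{MW}.

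By Theorem \ref{Thm: maximum principle}(ii), the closure of a component of $\reg V$ or of $\reg V^*$ is weakly minimal away from the edge. It is therefore not contained in $Q$. This follows from Lemma \ref{Lem: edge}(i) at an edge point, and from the test function $|x|^2$ at an interior point. Unique continuation now gives $V=V^*$. Near an interior regular point, $\lim F_i$ and $E$ are both constant on each side of $\reg V$, and they agree outside $Q$. Hence they coincide, and the last statement follows from Theorem \ref{Thm: known}(iii).
\end{proof}

\subsection{Sheets along an edge}

\begin{proposition}\label{Prop: half planes}
Let $V\neq0$ be a limit of local minimizers $F_j$ in a wedge $\Omega_0\times\R^{n-1}$, for metrics converging to the Euclidean one. Suppose that $\spt\|V\|$ is a union of half-hyperplanes bounded by the edge. Then it is a single half-hyperplane, orthogonal to one of the faces.
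\end{proposition}

\begin{proof}
{\bf Step 1.} {\em The edge has zero capacity in $\bd F_j$.}

No non-empty union of rays from the vertex is a minimizing boundary in $\Omega_0$. Indeed, since $\theta<\pi$, two consecutive rays can be joined by a shortcut, and a single ray makes an acute angle with some face. Hence a minimizing cone in $\Omega_0\times\R$ contains no ray of the edge. Its link then consists of great circle arcs which meet the sides of a lune orthogonally and avoid its tips. So the cone is $\Omega_0\times\{0\}$.

By dimension reduction, outside a set of dimension at most $n-3$, each edge point of $\bd F_j$ has a tangent cone $\Omega_0\times\R^{n-2}$ of multiplicity one. The theorem of Edelen and Li \cite[Theorem 1.1]{EL}, in its Riemannian version, says that $\bd F_j$ is a $C^{1,\alpha}$ graph over this cone near such a point. Thus the complement of the regular part $R_j\subset M^\circ$ in $\bd F_j$ is a countable union of compact sets of finite $\mH^{n-2}$-measure. By the area bound in Lemma \ref{Lem: sets}(ii), it has zero $2$-capacity.

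{\bf Step 2.} {\em The total curvature tends to zero.}

By Step 1, the stability inequality holds on $R_j$ for all compactly supported Lipschitz functions $\varphi$ on the wedge. Since $\bd_\nu\ell\le-c$, the divergence theorem for $\varphi^2\nabla\ell$ gives $\int_{\bd R_j}\varphi^2\le C\int_{R_j}(\varphi^2+|\nabla\varphi|^2)$. So the second fundamental forms $A_j$ are locally bounded in $L^2$, uniformly in $j$. They tend to zero away from the edge by Theorem \ref{Thm: known}(iii), and $V$ has no mass on the edge. Hence $\int|A_j|\to0$ on bounded sets.

{\bf Step 3.} {\em Slicing.}

By the coarea formula, there are $z_j$ with $|z_j|\le1$ such that $\bd F_j\cap\{z=z_j,\ |x'|\le1\}$ consists of disjoint smooth curves in $R_j$, along which the unit normal of $R_j$ has total variation $o(1)$. Let $H$ be one of the half-hyperplanes. By smooth convergence, one of the curves starts on $\{|x'|=1\}$ near $H$ and heads towards the vertex. Its direction changes by $o(1)$, and $\Omega_0$ contains no line, so it cannot return to $\{|x'|=1\}$. It therefore ends on a face, where the normal of $R_j$ is tangent to that face. Thus $H$ is orthogonal to this face.

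Suppose that there are two half-hyperplanes $H_1,H_2$. Their curves end on different faces $\Pi_1,\Pi_2$. Measured from $\Pi_1$, the angle of $H_1$ is $\pi/2$, and that of $H_2$ is $\theta-\pi/2<\pi/2$. So the endpoints of the two curves are interlaced on the boundary of $\Omega_0\cap\{|x'|\le1\}$. Then the curves meet, which is a contradiction.
\end{proof}

\subsection{Separation of components}

\begin{theorem}\label{Thm: separation}
Let $V$ be tame in $O$, and let $Z_1$ be the closure in $O$ of a union of components of $\reg V$. Let $Z_2$ be either
\begin{itemize}
\item[(a)] the closure of the union of the other components; or
\item[(b)] $\ol F$, where $F$ is inward locally minimizing in $O$ and $Z_1\cap\ol F\cap M^\circ$ has dimension at most $n-7$.
\end{itemize}
Then $Z_1\cap Z_2=\emptyset$.
\end{theorem}

\begin{proof}
The two proofs run in parallel. Once (a) is known, we may assume in (b) that $Z_1=\spt\|V\|$.

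{\bf Step 1.} {\em The smooth part.}

In $M^\circ$, both sets are weakly minimal by Theorem \ref{Thm: maximum principle}(ii) and Lemma \ref{Lem: examples}, and their intersection is small. So it is empty, by Theorem \ref{Thm: maximum principle}(iii).

{\bf Step 2.} {\em The edge.}

Suppose that $Z_1\cap Z_2$ contains an edge point outside $T_V$, and blow up there. By Lemma \ref{Lem: edge}, the limits of $Z_1$ and $Z_2$ are non-empty and disjoint off the edge. We obtain data of the same kind in a Euclidean wedge, still denoted $V,Z_1,Z_2$. Now $V$ is a cone and a limit of local minimizers, and $0\in Z_1\cap Z_2$. In case (b), the set $F$ is inward minimizing by Lemma \ref{Lem: sets}(ii). By Lemma \ref{Lem: cleaning}, $\spt\|V\|$ is a Hausdorff limit of boundaries of local minimizers, so it is weakly minimal.

Let $T$ be the space of translations along the edge which preserve $\|V\|$. Suppose that $\dim T\le n-2$. If $Z_1\cap Z_2\subset T$, then both sets are weakly minimal off $T$, contrary to Theorem \ref{Thm: maximum principle}(iii). So they meet at an edge point outside $T$, and blowing up there increases $\dim T$. After finitely many steps, $\dim T=n-1$. By Proposition \ref{Prop: half planes}, $\spt\|V\|$ is then a single half-hyperplane $H$, orthogonal to a face. In case (a) this is already a contradiction.

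In case (b), the two sectors into which $H$ divides the wedge have angles at most $\pi/2$, and $F$ stays at a positive angle from $H$ by Lemma \ref{Lem: edge}(ii). The part $F_1$ of $F$ in one of these sectors has $0\in\ol{F_1}$, and lies within an angle $\beta<\pi/2$ of a face $\Pi$. Then $F_1$ is inward minimizing in the whole half-space bounded by the hyperplane of $\Pi$. Let $e\in\R^2$ point into this half-space, at an angle in $(\beta+\pi/2,\pi)$ from $\Pi$. The function $f=\langle e,x'\rangle+|x'|^2$ has a local maximum on $\ol{F_1}$ at $0$, where $\cL f>0$ and $\bd_\nu f<0$. This contradicts Lemma \ref{Lem: examples}.

{\bf Step 3.} {\em Corners and isolated points.}

Near an edge point outside $T_V$, each $Z_i$ is now empty or equal to $\spt\|V\|$ or $\ol F$. So it is weakly minimal there. Go through the remaining strata, minus $T_V$, in order of decreasing dimension. On each of them the two sets are disjoint by Theorem \ref{Thm: maximum principle}(iii), and weakly minimal by Theorem \ref{Thm: maximum principle}(ii). Finally, apply Theorem \ref{Thm: maximum principle}(iii) at the points of $T_V$.
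\end{proof}

By (a), the components of the support of a tame varifold are exactly the closures of the components of its regular part. They form a locally finite family, and each has constant multiplicity. We call them the \emph{components} of the varifold.

\begin{lemma}\label{Lem: touching}
Let $F_j$ be local minimizers in $O$ which are inward locally minimizing with a common $\delta$, and suppose that $F_j\to F$ and $|\bd F_j|\to W$. Let $\Sigma$ be a component of a tame varifold with $\Sigma\cap\ol F\subset\spt\|W\|$. Then either $\Sigma\cap\ol F=\emptyset$, or $\Sigma$ is a component of $W$.
\end{lemma}

\begin{proof}
If $\Sigma$ meets $\ol F$, then by Theorem \ref{Thm: separation}(b) it does so at a point $x\in M^\circ$ where both $\Sigma$ and $W$ are smooth. Since $F$ has positive density at $x$, it contains one side of $\reg W$ near $x$. If $\reg W$ is tangent to $\bd M$ at $x$, it contains the side facing away from $\bd M$. By hypothesis, $\Sigma$ does not enter this side. The strong maximum principle, or the Hopf lemma at a boundary point, shows that the two hypersurfaces agree near $x$. Unique continuation finishes the proof.
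\end{proof}

\begin{definition}
Let $\cM$ be the set of compact components of admissible varifolds in open subsets of $M$. We call $\Sigma\in\cM$ \emph{minimizing} if $\Sigma=\bd F$ for a local minimizer $F$ in a neighborhood of $\Sigma$.
\end{definition}

Each $\Sigma\in\cM$ has the properties listed in Theorem \ref{Thm: main}. Only stationarity across the finitely many exceptional points needs comment. Cutting off the radial field near such a point costs at most a multiple of the mass of a small ball. So the monotonicity formula holds there, $\mH^n(\Sigma\cap B_r)\le Cr^n$, and the point is removable.

It remains to prove that $\cM$ is infinite.

\section{Min-max constructions}\label{Sec: min-max}

In this section and the next, \emph{we assume that $\cM$ is finite}.

\subsection{The core}
Since the regular parts are connected, no member of $\cM$ contains another. So we can fix connected open neighborhoods $N'_\Sigma\subset\subset N_\Sigma$ of each $\Sigma\in\cM$, such that $N_\Sigma$ contains no other member, and disjoint members have neighborhoods with disjoint closures. If $\Sigma$ is minimizing, we take $N_\Sigma$ so small that the set bounded by $\Sigma$ minimizes perimeter in $N_\Sigma$. In that case $N_\Sigma\setminus\Sigma$ has exactly two components, the \emph{sides} of $\Sigma$, because each component is adjacent to the connected hypersurface $\reg\Sigma$.

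Choose a maximal family of disjoint minimizing members, and let $U$ be a component of the complement of their union. By maximality,
\begin{equation}\label{Eq: core}
U\text{ contains no minimizing member of }\cM.
\end{equation}
Whenever a side of a member $\Sigma$ of the family lies in $U$, glue a copy $N_l$ of $N_\Sigma$ to $U$ along this side. We obtain a space $U'\supset\supset U$ which is locally isometric to $M$. The boundary $\Gamma$ of $U$ in $U'$ is a disjoint union of minimizing hypersurfaces $\Gamma_l\subset N'_l\subset\subset N_l$. Put $A_l=\mH^n(\Gamma_l)$, and label them so that $A:=A_1$ is the largest. If the family is empty, then $U=U'=M$, and we put $A=0$.

Let $\hU$ be the compact space obtained by gluing $\Gamma\times[0,1]$ to $U\cup\Gamma$ along $\Gamma\times\{0\}$. It carries the natural distance and volume. A \emph{configuration} is a set
\[
E=E_0\cup\bigcup_l(\Gamma_l\times I_l)\subset\hU,
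\]
taken modulo null sets, where $E_0\subset U$ has finite perimeter and each $I_l\subset[0,1]$ is a finite union of intervals. Extend $E_0$ to $\widetilde E\subset U'$ by adding $N_l\setminus U$ for those $l$ for which $I_l$ contains an interval $(0,t)$. Define
\[
\mu_E=\|\bd\widetilde E\|+\sum_l\ \sum_{t\in\bd I_l\cap(0,1)}\mH^n\llcorner(\Gamma_l\times\{t\}),\qquad \hP(E)=\mu_E(\hU).
\]
The functional $\hP$ is submodular and is invariant under taking complements in $\hU$. On subsets of $U$ it agrees with the perimeter in $U'$.

If $E_i\to E$ in $L^1$ and $\mu_{E_i}\to\mu$, then $\mu\ge\mu_E$. Indeed, the extension across $\Gamma_l$ changes in the limit only if a point of $\bd I_l$ tends to $0$, and the corresponding slice pays for the change. In particular, the sublevel sets of $\hP$ are compact in $L^1$.

We also record a \emph{truncation property}. Suppose that $G\subset U'$ agrees with $\widetilde E$ outside a compact subset of $U'$. Then replacing $G$ by $\widetilde E$ outside $U$ does not increase its perimeter. This is Lemma \ref{Lem: sets}(i), applied in each $N_l$.

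\subsection{Families and widths}
A map from a complex to a metric space has \emph{oscillation less than $\delta$} if every point has a neighborhood whose image has diameter less than $\delta$.

\begin{definition}
A \emph{$p$-complex} is a finite $p$-dimensional simplicial complex $K$ with a free simplicial involution $x\mapsto-x$, such that the class $\lambda\in H^1(K/\pm;\mathbb Z_2)$ of the double cover satisfies $\lambda^p\ne0$. A \emph{$(p,\delta)$-family} is a map $\Phi$ from a $p$-complex to the configurations, of oscillation less than $\delta$ in $L^1$, such that $\Phi(-x)=\hU\setminus\Phi(x)$. The \emph{width} $\omega_p$ is the infimum of the numbers $a$ such that, for every $\delta>0$, some $(p,\delta)$-family has $\hP\le a$.
\end{definition}

\begin{lemma}\label{Lem: upper bound}
For $p\ge1$ we have $\omega_p\le pA+Cp^{1/(n+1)}$.
\end{lemma}

\begin{proof}
Divide $M$ into finitely many Lipschitz pieces, each bi-Lipschitz to a bounded subset of $\R^{n+1}$. Identify $\R^{p+1}$ with a space of polynomials $Q_x$ on $\R^{n+1}$ of degree at most $Cp^{1/(n+1)}$, and also with the space of polynomials $q_x$ of degree at most $p$ in one variable. For $x\in S^p$, let $E_0$ be the part of $U$ given by $\{Q_x>0\}$ in each piece, and let $I_l=\{t:q_x(t+2l)>0\}$. This family is continuous and odd. By Crofton's formula, $P(\widetilde E)\le Cp^{1/(n+1)}$. The sets $I_l$ have at most $p$ boundary points in $(0,1)$ altogether.
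\end{proof}

\subsection{Critical pairs}
Fix $p\ge2$. As in \cite{WZ}, we keep track of a set together with a limit of boundaries. A \emph{pair} $Y=(E,\mu)$ consists of a configuration and a measure $\mu\ge\mu_E$ on $\hU$. Its mass is $\M(Y)=\mu(\hU)$. Let $\cY$ be the set of pairs of mass at most $\omega_p+1$.

We identify $Y$ with the element $(2\cdot1_E-1,\mu)$ of a normed space, using the $L^1$ norm for functions and the dual Lipschitz norm for measures. Then $\cY$ is compact. Taking the complement of $E$ is a linear involution, and we call maps which respect it \emph{odd}. Lower semicontinuity and the locality of $\mu_E$ give two properties.
\begin{itemize}
\item[(C)] Any limit of convex combinations of elements of $\cY$, whose configurations all converge to the same $E$, lies in $\cY$.
\item[(L)] Let $Y$ be a pair, and let the pairs $Y_j$ agree with $Y$ outside disjoint compact sets $Q_j$ of small diameter. Then $Y+\sum_j(Y_j-Y)$ is a pair.
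\end{itemize}
For (L), note that a change in a set of small diameter cannot alter the sets $I_l$.

\begin{definition}
An \emph{$(\eps,\delta)$-deformation} of $Y$ in a compact set $Q$ is a finite sequence of pairs which starts at $Y$ and agrees with $Y$ outside $Q$, whose steps are shorter than $\delta$, whose masses are at most $\M(Y)+\delta$, and whose last mass is less than $\M(Y)-\eps$. We call $Y$ \emph{reducible} in $Q$ if, for some $\eps>0$, every pair within $\eps$ of $Y$ has an $(\eps,\delta)$-deformation in $Q$ for every $\delta>0$. We call $Y$ \emph{critical} if
\begin{itemize}
\item[(i)] it is irreducible in all sufficiently small closed annuli around each point of $\hU$; and
\item[(ii)] all but at most $2^{p+1}$ points are centers of closed balls in which it is irreducible.
\end{itemize}
\end{definition}

\begin{proposition}\label{Prop: structure}
If $(E,\mu)$ is critical, then
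\begin{equation}\label{Eq: structure}
\mu=\sum_im_i\,\mH^n\llcorner\Sigma_i+\sum_l(\mH^n\llcorner\Gamma_l)\times\sigma_l+\alpha.
\end{equation}
Here the $\Sigma_i\subset U$ are disjoint members of $\cM$, the $m_i$ are positive integers, each $\sigma_l$ is a finite sum of unit Dirac masses on $[0,1]$, and $\alpha$ is supported on at most $2^{p+1}$ points. The first sum determines $E_0$ up to taking the complement.
\end{proposition}

\begin{proof}
Suppose that the pair is irreducible in a compact set $Q$ of small diameter. It is then a limit of pairs $Y_i=(E_i,\mu_i)$ which have no $(\eps_i,\delta_i)$-deformation in $Q$, where $\eps_i\to0$. The excess $\mu_i-\mu_{E_i}$ can be removed gradually, so its mass in $Q$ is at most $\eps_i$. Thus $\mu_{E_i}\to\mu$ in the interior of $Q$.

Let $B\subset\subset U'$ be open, with $\ol B\cap(U\cup\Gamma)\subset Q$. We claim that the sets $\widetilde E_i$ satisfy Definition \ref{Def: amv} in $B$, for some smaller $\delta_i'$. Otherwise, truncation turns an offending sequence of sets into a sequence of configurations $G_k$. Join the pairs $(G_k,\mu_{G_k}+\mu_i-\mu_{E_i})$ by segments. By (C) and compactness, if $\delta_i'$ is small, these segments lie as close as we like to pairs that agree with $Y_i$ outside $Q$. This yields an $(\eps_i,\delta_i)$-deformation of $Y_i$, a contradiction.

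So, in the interior of $Q$, the measure $\mu$ is a sum of slices $\Gamma_l\times\{t\}$ and the weight of an almost minimizing varifold supported in $U\cup\Gamma$. Apply Lemma \ref{Lem: touching} with $F_j=U'\setminus U$. Each component of this varifold is either a piece of $\Gamma$ or disjoint from $\Gamma$.

This describes $\mu$ away from the finite set $T$ in (ii). Put $\alpha=\mu\llcorner T$. Since $\reg\Gamma_l$ is connected, $\mu-\alpha$ has the stated form on the cylinders. The restriction of $\mu-\alpha$ to $U$ is the weight of a tame varifold in $U'$ whose support meets $\Gamma$ at most in $T$. By Theorem \ref{Thm: maximum principle}(iii), the support misses $\Gamma$. By (i), the varifold is admissible in $U$, so its components belong to $\cM$. The last statement follows from Lemma \ref{Lem: tame}, since $U$ is connected.
\end{proof}

Let $\cK$ be the closure of the set of critical pairs of mass $\omega_p$. Because $\cM$ is finite, the data
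\[
\sum_im_i\,\mH^n\llcorner\Sigma_i,\qquad E_0,\qquad \sigma_l([0,1])
\]
take only finitely many values. A limit of pairs with fixed data again has the form \eqref{Eq: structure}, with the same data. So $\cK$ is a finite disjoint union of compact sets on which the data are constant. We call these sets \emph{blocks}. Taking complements sends each block to a different block.

\subsection{Localization}
The following is a form of Pitts' combinatorial argument \cite[4.10]{Pi}. The distance to the empty set is taken to be infinite.

\begin{proposition}\label{Prop: localization}
For each $\kappa>0$ there is $\eps>0$ with the following property. For every $\delta>0$ there are a $p$-complex $K$ and an odd map $Y:K\to\cY$ of oscillation less than $\delta$, such that $\M(Y)\le\omega_p+\delta$ everywhere, and $\M(Y)\le\omega_p-\eps$ wherever $\dist(Y,\cK)\ge\kappa$.
\end{proposition}

\begin{proof}
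{\bf Step 1.} {\em Choice of the regions.}

A pair which is not critical is reducible in each of $2^{p+1}$ disjoint compact sets, annuli or balls, of arbitrarily small diameter. Consider the compact set of pairs with mass $\omega_p$ and distance at least $\kappa/4$ from $\cK$. For $i=p,p-1,\dots,0$ in turn, cover it by finitely many open sets, each equipped with a list of $2^{p+1}$ disjoint regions, as follows.
\begin{itemize}
\item For some $\eps_i>0$ and all $\delta$, each pair in one of the open sets has $(\eps_i,\delta)$-deformations in all the regions on its list.
\item The regions at level $i$ have diameter less than the distance between any two regions on one list of a higher level.
\end{itemize}
Choose $\eps<\min_i\eps_i/2$ so small that each cover contains all pairs with $|\M-\omega_p|\le3\eps$ and distance at least $\kappa/4$ from $\cK$. By taking the regions and $\eps$ small, we may also assume the following: two pairs which agree outside a region, and whose masses differ by at most $3\eps$, are within $\kappa/(4p+4)$ of each other.

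{\bf Step 2.} {\em The deformation.}

Take a $(p,\delta')$-family $\Phi$ on $K$ with $\hP\le\omega_p+\delta'$. Below, $o(1)$ refers to $\delta'\to0$. Subdivide $K$ finely, and interpolate linearly between the pairs $(\Phi(v),\mu_{\Phi(v)})$ at the vertices. By (C), we obtain an odd map $Y:K\to\cY$ with $\M\le\omega_p+o(1)$ and oscillation $o(1)$. Subdivide again, so that $Y$ varies by $o(1)$ on each simplex.

Call a simplex $\tau$ \emph{active} if the value $Y_\tau$ at its barycenter has mass more than $\omega_p-3\eps$ and distance more than $\kappa/4$ from $\cK$. By induction on $i$, assign to each active $i$-simplex $\tau$ a region $Q_\tau$ from a level $i$ list for $Y_\tau$, disjoint from the regions of its proper faces. This is possible because there are fewer than $2^{p+1}$ proper faces, and each excludes at most one region. Choose a $(2\eps,\delta')$-deformation of $Y_\tau$ in $Q_\tau$, and stop it as soon as the mass has dropped by $2\eps$. Regard it as a step function $Y_\tau(t)$ on $[0,1]$. Make all choices equivariantly.

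Let $b_\tau(x)$ be the barycentric coordinates of $x$ in the barycentric subdivision, and put
\[
Y'(x)=Y(x)+\sum_{\tau\text{ active}}\Big(Y_\tau\big(\min\{1,(p+1)b_\tau(x)\}\big)-Y_\tau\Big).
\]
The simplices with $b_\tau(x)>0$ form a chain of length at most $p+1$, so their regions are disjoint. By (L) and compactness, $Y'(x)$ is within $o(1)$ of $\cY$. Replace it, equivariantly, by a nearest point of $\cY$. The resulting map has oscillation $o(1)$, satisfies $\M(Y')\le\M(Y)+o(1)$, and is within $\kappa/2$ of $Y$.

Suppose that $\dist(Y'(x),\cK)\ge\kappa$ and $\M(Y(x))\ge\omega_p-2\eps$. Then all the simplices in the chain at $x$ are active, and one of them has $b_\tau(x)\ge1/(p+1)$. Its deformation is carried out in full, so $\M(Y'(x))\le\omega_p-2\eps+o(1)$.
\end{proof}

\section{Removing blocks and proof of the main theorem}\label{Sec: removal}

\begin{definition}
A block is \emph{removable} if it has a closed neighborhood $\cO\subset\cY$, and there is $\gamma>0$, such that for every $\eta>0$ the following holds for all small $\delta$. Let $K$ be a $p$-complex. Let $Y=(\Phi,\mu):K\to\cY$ have oscillation less than $\delta$ and mass at most $\omega_p+\delta$, and let $\chi:K\to[0,1]$ be continuous with $Y(\spt\chi)\subset\cO$. Then there is a map $\Psi$ from $K$ to the configurations, of oscillation less than $\eta$, with
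\[
\Psi=\Phi\ \text{ on }\{\chi=0\},\qquad \hP(\Psi)\le\M(Y)+\eta\ \text{ on }K,\qquad \hP(\Psi)\le\omega_p-\gamma\ \text{ on }\{\chi=1\}.
\]
\end{definition}

A block is removable exactly when its complement is. It is essential that the loss $\eta$ is arbitrarily small while $\cO$ stays fixed, because we have no control over $\eps$ in Proposition \ref{Prop: localization}.

\subsection{Monotone deformations}
Let $N$ be an open subset of $U$, possibly together with one of the cylinders. Given a configuration $E$ and a step size $s>0$, define a chain $E=F^0\subset F^1\subset\cdots$ as follows. Among the configurations $G$ with
\[
F^k\subset G\subset E\cup N,\qquad \vol(G\setminus F^k)\le s,
\]
let $F^{k+1}$ be a minimizer of $\hP$ of largest volume. For large $k$, the union $F$ of the chain is a competitor, and it is a minimizer by lower semicontinuity. So the chain reaches $F$ after finitely many steps. We call $F$ a \emph{terminal set} of $E$, whatever the step size. It satisfies
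\begin{equation}\label{Eq: terminal}
\hP(G)>\hP(F)\quad\text{if }F\subset G\subset F\cup N\text{ and }0<\vol(G\setminus F)\le s.
\end{equation}
Moreover,
\begin{equation}\label{Eq: chain}
\hP(F^k)\le\hP(G)\quad\text{if }E\subset G\subset F^k.
\end{equation}
Indeed, if \eqref{Eq: chain} holds for $k$ and $E\subset G\subset F^{k+1}$, then
\[
\hP(F^{k+1})\le\hP(G\cup F^k)\le\hP(G)+\hP(F^k)-\hP(G\cap F^k)\le\hP(G).
\]

\begin{lemma}\label{Lem: monotone}
Let $\cE$ be a compact set of configurations on which $\hP$ is bounded. For every $\eta>0$ the following holds for all small $\delta$. Let $\Phi$ be a map from a $p$-complex to the configurations, of oscillation less than $\delta$, and let $\chi$ be a continuous function with values in $[0,1]$ and $\Phi(\spt\chi)\subset\cE$. Then there is a map $\Psi$ of oscillation less than $\eta$ such that:
\begin{itemize}
\item[(i)] $\Psi=\Phi$ where $\chi=0$, and $\hP(\Psi)\le\hP(\Phi)+\eta$ everywhere;
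\item[(ii)] if $\chi(x)=1$, there is a terminal set $F$ of an element of $\cE$ such that $\hP(\Psi(x))\le\hP(\Phi(x)\cup Q)+\eta$ for every configuration $Q\subset F$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $s$ be much smaller than $\eta/(p+1)$, and fix a chain of step size $s$ for each $E\in\cE$. By \eqref{Eq: chain}, compactness and lower semicontinuity, there is $r(E)\in(0,s)$ with the following property. If $\hP(G)\le\sup_\cE\hP+1$ and $\vol(E\setminus G)<r(E)$, then $\hP(G\cap F^k)\ge\hP(F^k)-s$ for all $k$. By submodularity, for such $G$,
\begin{equation}\label{Eq: union}
\hP(G\cup F^k)\le\hP(G)+s.
\end{equation}

Cover $\cE$ by finitely many balls with centers $E_j$ and radii $r(E_j)/2$, and take $\delta$ smaller than these radii. Subdivide the complex finely. For each vertex $v$ whose star meets $\spt\chi$, choose $E_j$ within $r(E_j)$ of all the values of $\Phi$ on the star. Regard its chain as a step function $F_v(t)$ on $[0,1]$. Let $t_v=\chi\min\{1,(p+1)b_v\}$, where $b_v$ is the barycentric coordinate, and define
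\[
\Psi(x)=\Phi(x)\cup\bigcup_{t_v(x)>0}F_v(t_v(x)).
\]
There are at most $p+1$ terms in the union, and the oscillation is $O((p+1)s)$. Taking the unions one at a time and using \eqref{Eq: union} proves (i).

If $\chi(x)=1$, then $t_v(x)=1$ for some $v$, and we put $F=F_v(1)$. For $Q\subset F$, the same unions applied to $\Phi(x)\cup Q$ also produce $\Psi(x)$. This proves (ii) when $\hP(\Phi(x)\cup Q)\le\hP(\Phi(x))$. Otherwise (ii) follows from (i).
\end{proof}

We will apply this lemma with $\cE$ the set of configurations of the pairs in $\cO$. The terminal sets of these configurations will be called the terminal sets of $\cO$.

\begin{lemma}\label{Lem: filling}
Let $(E_j,\mu_j)\to(E,\mu)\in\cK$, and let $F_j$ be a terminal set of $E_j$. Suppose that the open set $O\subset N\cap U$ is contained in $E$ and misses the hypersurfaces $\Sigma_i$ in \eqref{Eq: structure}. Then each compact subset of $O$ is contained in $F_j$ for large $j$.
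\end{lemma}

\begin{proof}
By \eqref{Eq: terminal}, $F_j$ is outward locally minimizing in $O$. Also $\vol(O\setminus E_j)\to0$. Consider a ball in $O$ whose closure contains no atom of $\mu$. Apply \eqref{Eq: chain} to the set obtained by replacing $F_j$ with $E_j$ in a slightly smaller ball $B$, chosen by the coarea formula. This gives
\[
P(F_j;B)\le P(E_j;B)+\mH^n(\bd B\setminus E_j)\to0.
\]
Now apply Lemma \ref{Lem: cleaning}.
\end{proof}

\subsection{Sheets in the cylinders, and atoms}

\begin{proposition}\label{Prop: cylinder}
A block with $\sigma_l\ne0$ for some $l$ is removable.
\end{proposition}

\begin{proof}
The side $D=N_l\cap U$ is connected and misses the $\Sigma_i$. After taking complements, we may assume that $D\subset E_0$ on the block. Let $N=D\cup(\Gamma_l\times[0,1])$. Write $d=\dist(\cdot,\Gamma_l)$, fix $t_0>0$ with $\{d\le3t_0\}\subset N'_l$, and put
\[
Q_t=(U\cap\{d<t\})\cup(\Gamma_l\times[0,1]).
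\]

\begin{claim}\label{Claim: collar}
If $\cO$ is small enough, then every terminal set of $\cO$ contains $Q_{2t_0}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{Claim: collar}]
It suffices to consider terminal sets $F_j$ of pairs converging to a point of the block. By Lemma \ref{Lem: filling}, they eventually contain each compact subset of $D$. Let $G_j$ minimize the perimeter in $U'$ among the sets $G$ with
\[
U\setminus N'_l\subset G\subset(U\setminus N'_l)\cup(F_j\cap U).
\]

We first check that $G_j$ is a local minimizer in $N'_l$. If $X\subset D$ has small volume, then submodularity and \eqref{Eq: terminal} give
\[
P((F_j\cap U)\cup X)-P(F_j\cap U)\ge\hP(F_j\cup X)-\hP(F_j)\ge0.
\]
So a competitor for $G_j$ can be intersected inside $N'_l$ first with $U$, and then with $F_j$, without increasing its perimeter. The result satisfies the constraint.

Next, $U$ can be approximated from inside. Remove finitely many balls of small total boundary area which cover $\Gamma_l\setminus\reg\Gamma_l$, and push the rest of $\Gamma_l$ slightly into $U$ with a tangential field. The resulting set stays away from $\Gamma_l$, so it satisfies the constraint for large $j$. Hence $\limsup P(G_j)\le P(U)$.

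Any limit of the $G_j$ therefore minimizes perimeter in $N_l$. Its boundary there is compact, and so it consists of members of $\cM$. The only member in $N_l$ is $\Gamma_l$. Thus $G_j\to U$ and $\|\bd G_j\|\to\|\bd U\|$. By Lemma \ref{Lem: cleaning}, $G_j$ contains a neighborhood of $U\cap\{2t_0\le d\le3t_0\}$ for large $j$. Then $\bd G_j\cap\{d<2t_0\}$ is compact, so it too is contained in $\Gamma_l$. Hence $G_j$, and with it $F_j$, contains $U\cap\{d<2t_0\}$.

Finally, suppose that the set $I_l$ of $F_j$ had a gap. Filling a short initial piece of the first gap would only move a slice, possibly $\Gamma_l$ itself. This contradicts \eqref{Eq: terminal}.
\end{proof}

Apply Lemma \ref{Lem: monotone}. Where $\chi(x)=1$, the coarea formula provides $t\in(t_0,2t_0)$ with
\[
\hP(\Psi(x))-\eta\le\hP(\Phi(x)\cup Q_t)\le\M(Y(x))-\mu(x)(Q_{t_0})+t_0^{-1}\vol(D\setminus\Phi(x)).
\]
The set $Q_{t_0}$ is an open neighborhood of the cylinder, which has measure at least $A_l$ on the block. So if $\cO$ and $\delta$ are small, the right side is at most $\omega_p-A_l/2$.
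\end{proof}

\begin{proposition}\label{Prop: atoms}
A block with $\alpha\neq0$ and all $\sigma_l=0$ is removable.
\end{proposition}

\begin{proof}
A pair near the block cannot dominate a whole slice $\Gamma_l\times\{t\}$. So each of its sets $I_l$ is empty or all of $[0,1]$, and $\widetilde E$ depends continuously on the pair. Let $\pi:\hU\to U\cup\Gamma$ be the projection. Then $\|\bd\widetilde E\|\le\pi_*\mu$.

For a vector field $X$ on $U'$, let $h_X(x)$ be the maximum of $\Div_SX(x)$ over all $n$-planes $S$. For a pair in the block, $\pi_*\mu$ has an atom $y$. Let $X$ be the inward radial field at $y$, cut off at scale $r$. Then $h_X$ is continuous, is bounded independently of $r$, and equals $-n$ at $y$. Hence $\int h_X\,d\pi_*\mu<0$ for small $r$.

The function $h_X$ is convex in $X$. A partition of unity therefore gives tangential fields $X(Y)$, depending continuously on $Y$ in a neighborhood $\cO$ of the block, with $\int h_{X(Y)}\,d\pi_*\mu\le-2c<0$. Their flows $\phi_t$ satisfy
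\[
P(\phi_t(\widetilde E))\le\int\big(1+th_{X(Y)}+o(t)\big)\,d\pi_*\mu\le\M(Y)-ct
\]
for $0\le t\le t_0$. Define $\Psi(x)$ by flowing for time $\chi(x)t_0$ and then truncating.
\end{proof}

\subsection{Components of high multiplicity}
Call a member $\Sigma\subset U$ of $\cM$ \emph{expanding} if $N'_\Sigma$ contains a set of positive volume which is inward locally minimizing in $U$.

\begin{lemma}\label{Lem: Frankel}
Any two expanding members intersect.
\end{lemma}

\begin{proof}
Otherwise there are inward locally minimizing sets $C_1,C_2\subset\subset U$ of positive volume with disjoint closures. Let $G$ minimize the perimeter in $U'$ subject to $C_1\subset G\subset U\setminus C_2$. Applying Lemma \ref{Lem: sets}(i) to each of the three obstacles shows that $G$ is a local minimizer in $U'$. Since $U$ is connected, some component of $\bd G$ meets $U$. By Lemma \ref{Lem: touching}, this component misses $\Gamma$. It is then a minimizing member of $\cM$ in $U$, contrary to \eqref{Eq: core}.
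\end{proof}

\begin{proposition}\label{Prop: multiplicity}
A block is removable if it has a component $\Sigma=\Sigma_i$ with $m_i\ge3$ which is not expanding.
\end{proposition}

\begin{proof}
Let $N=N_\Sigma$ and $N'=N'_\Sigma$. Write $N\setminus\Sigma=D^+\sqcup D^-$, where the open sets $D^+$ and $D^-$ lie inside and outside $E_0$, respectively. One of them may be empty. Consider the following property of the block.
\begin{itemize}
\item[$(*)$] For some $\cO$ and some $c>0$, every terminal set of $\cO$ contains a ball of radius $c$ centered on $\Sigma$.
\end{itemize}

{\bf Step 1.} {\em A block with property $(*)$ is removable.}

Choose finitely many thin open boxes $Q\subset N$ around regular points of $\Sigma$, with $P(Q)<\frac52\mH^n(\Sigma\cap Q)$, such that each ball of radius $c$ centered on $\Sigma$ contains one of them. Shrink $\cO$. Since $m_i\ge3$, every $(E,\mu)\in\cO$ then satisfies
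\[
\hP(E\cup Q)\le\mu(\hU\setminus Q)+P(Q)\le\omega_p-\tfrac14\mH^n(\Sigma\cap Q).
\]
Now apply Lemma \ref{Lem: monotone}.

{\bf Step 2.} {\em If $(*)$ fails, there is a barrier in $D^+$.}

In this case there are terminal sets $F_j$, of pairs converging to a point of the block, which contain no ball of radius $1/j$ centered on $\Sigma$. Let $G_j$ minimize $P(\cdot\,;N)$ among the subsets of $F_j$ that agree with $F_j$ outside $N'$. Then $G_j$ is inward minimizing in $N'$. It is also outward locally minimizing in $N$, because a competitor can be intersected with $F_j$, by \eqref{Eq: terminal} and Lemma \ref{Lem: sets}(i).

Pass to a subsequence with $G_j\to F$ and $|\bd G_j|\to W$ in $N'$. By Lemma \ref{Lem: cleaning}, each point of $\ol F\setminus\spt\|W\|$ has a neighborhood which lies in $G_j\subset F_j$ for large $j$. Hence $\Sigma\cap\ol F\subset\spt\|W\|$.

Suppose that $\Sigma$ were a component of $W$. By Theorem \ref{Thm: separation}(a), it would have a neighborhood whose boundary misses $\spt\|W\|$. By Lemma \ref{Lem: cleaning}, this boundary would also miss $\bd G_j$ for large $j$. Then $\bd G_j$ would have a compact component in $N'$, contrary to \eqref{Eq: core}.

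Lemma \ref{Lem: touching} therefore gives $\Sigma\cap\ol F=\emptyset$. By Lemma \ref{Lem: sets}(ii), $\Sigma\cap\ol{G_j}=\emptyset$ for large $j$. Fix an open set $N''$ with $N'\subset\subset N''\subset\subset N$, and put $F^+=G_j\cap D^+$ for one large $j$. This set is outward locally minimizing in $N$ by Lemma \ref{Lem: sets}(iii), and its closure misses $\Sigma$. By Lemma \ref{Lem: filling}, it contains $D^+\cap(N''\setminus N')$.

{\bf Step 3.} {\em Conclusion.}

Suppose that $(*)$ fails both for the block and for its complement. Step 2 gives sets $F^\pm\subset D^\pm$ with disjoint closures in $N$. Their union is outward locally minimizing in $N''$, by Lemma \ref{Lem: sets}(iii). So $N''\setminus(F^+\cup F^-)$ is inward locally minimizing. This set lies in $N'$ and contains a neighborhood of $\Sigma$. Thus $\Sigma$ is expanding, contrary to hypothesis. Hence Step 1 applies to the block or to its complement.
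\end{proof}

\subsection{Counting}
Call a block \emph{good} if $\alpha=0$, all $\sigma_l=0$, and at most one $m_i$ exceeds $2$. By Lemma \ref{Lem: Frankel} and Propositions \ref{Prop: cylinder}, \ref{Prop: atoms} and \ref{Prop: multiplicity}, every other block is removable. The mass of a good block belongs to
\[
\mathcal A=\Big\{m\,\mH^n(\Sigma)+\sum_{\Sigma'\in\cM}m_{\Sigma'}\mH^n(\Sigma'):\ \Sigma\in\cM,\ m\in\mathbb Z_{\ge0},\ m_{\Sigma'}\in\{0,1,2\}\Big\}\cup\{0\}.
\]
This set does not depend on $p$, and it is contained in finitely many arithmetic progressions.

\begin{proposition}\label{Prop: gap}
For every $p\ge2$ we have $\omega_p\in\mathcal A$ and $\omega_p>\omega_{p-1}+A$.
\end{proposition}

\begin{proof}
If $A>0$, let $f(E)$ be the mean value of $2\cdot1_E-1$ on $\Gamma_1\times[\frac12,1]$. If $A=0$, take instead the mean value on a ball which misses all members of $\cM$. In both cases, $f$ is odd and Lipschitz, and $|f|=1$ on the good blocks.

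Choose $\kappa$ so small that the $3\kappa$-neighborhoods of the blocks are disjoint. We also require that $|f|>3/4$ on these neighborhoods for the good blocks, and that they lie in the corresponding sets $\cO$ for the other blocks.

Take the map $Y$ of Proposition \ref{Prop: localization}. For each block that is not good, use removability with a function $\chi$ which equals $1$ where $Y$ is within $\kappa$ of the block, and $0$ where it is farther than $2\kappa$. Make complementary choices for complementary blocks. We find $\eps'>0$ such that, for every $\eta>0$, there is a $(p,\eta)$-family $\Psi$ with $\hP(\Psi)\le\omega_p-\eps'$ except where $Y$ is within $\kappa$ of a good block. By the definition of $\omega_p$, a good block must exist. So $\omega_p\in\mathcal A$.

At the exceptional points, $|f(\Psi)|>3/4$. Subdivide $K$ finely. Let $K'$ be the union of the closed simplices on which $|f(\Psi)|\le3/4$, and let $K''$ be the union of the other closed simplices. On $K''$, the sign of $f(\Psi)$ is continuous and odd, so $\lambda$ vanishes on $K''/\pm$. Since $\lambda^p\ne0$, it follows that $\lambda^{p-1}\ne0$ on $K'/\pm$. Thus the $(p-1)$-skeleton of $K'$ is a $(p-1)$-complex, on which $\hP(\Psi)\le\omega_p-\eps'$. This finishes the proof if $A=0$.

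If $A>0$, then for each $x\in K'$ the set $I_1$ of $\Psi(x)$ has a boundary point in $(\frac12,1)$. Replace $I_1$ by $\{t\in[0,1]:t/2\in I_1\}$. This lowers $\hP$ by at least $A$, and at most doubles the oscillation. Hence $\omega_{p-1}\le\omega_p-\eps'-A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: main}]
Suppose that $\cM$ is finite. Cover $\mathcal A$ by $J$ arithmetic progressions, with differences $a_1,\dots,a_J>0$. Let $c$ be the least positive number of the form $ka_j-qA$, where $k$ and $q$ are integers and $1\le q\le J$.

Two of the numbers $\omega_p,\dots,\omega_{p+J}$ lie in the same progression. By Proposition \ref{Prop: gap}, the sequence $e_p=\omega_p-pA$ is strictly increasing, and therefore $e_{p+J}\ge e_p+c$. So $e_p$ grows at least linearly. This contradicts Lemma \ref{Lem: upper bound}, and hence $\cM$ is infinite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor: wedge}]
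Under these hypotheses, \cite[Theorem 5.6]{MW} states the following. A varifold which is stationary with free boundary and almost minimizing in small annuli is supported on an almost properly embedded FBMH that is $C^{2,\alpha}$ up to the edge. By Remark \ref{Rem: local}, this applies to a multiple of each $\Sigma$ in Theorem \ref{Thm: main}.
\end{proof}

\appendix

\section{Maximum principle for weakly minimal sets}\label{Sec: maximum principle}

\subsection{Examples}

\begin{proof}[Proof of Lemma \ref{Lem: examples}]
Subtracting $|x|^4$ makes a local maximum at the origin strict. The conditions on $f$ are open, so the definition passes to limits away from $\cC$. If a cone point were isolated in the limit, then $\rho^2$ would have a local maximum on an approximating set at a smooth point. This is impossible, since $\cL\rho^2>0$.

Let $F$ be inward locally minimizing. Suppose that $f$ has a strict local maximum $0$ on $\ol F$, at a point where $\cL f>0$ and $\bd_\nu f<0$. Near this point, $X=\nabla f/(|\nabla f|^2+\tau^2)^{1/2}$ has positive divergence, and $\langle X,\nu\rangle<0$. Apply the divergence theorem on $F_t=F\cap\{f>-t\}$ and let $\tau\to0$. For almost every small $t$, Fatou's lemma gives
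\[
0<\int_{F_t}\frac{\cL f(\nabla f,\nabla f)}{|\nabla f|^3}\le P(F;\{f>-t\})-\mH^n(F\cap\{f=-t\}).
\]
So removing $F_t$ decreases the perimeter, which is a contradiction.

Now let $F$ be a local minimizer, and let $f$ have such a maximum on $\bd F$. At an interior point, this contradicts stationarity for the field $(f+t)_+^2\nabla f$. At a point of $\bd M$, the gradient of $f$ points strictly inward, so $\{f>0\}$ is locally connected there. This set then lies in $F$ or in its complement, and the previous paragraph applies to the other one.
\end{proof}

\subsection{Comparison in a conformal metric}
Let $w>0$ be smooth on an open set $G\subset M\setminus\cC$, and put $\tilde g=w^{-2}g$. Assume that the second fundamental form $\mathrm{II}=\nabla\nu$ of each face satisfies
\begin{equation}\label{Eq: convex}
w\,\mathrm{II}-(\bd_\nu w)g>0.
\end{equation}
This says that the faces are strictly convex for $\tilde g$, so that $G$ is locally an intersection of strictly convex domains. A shortest path is then a geodesic. It meets $\bd M$ at most at its endpoints, and there it is transversal to every face.

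\begin{lemma}\label{Lem: comparison}
Let $Z$ be weakly minimal in $G$, and let $d$ be the $\tilde g$-distance from $Z$. Consider an open set of interior points outside $Z$, on which $d$ is realized by geodesics $\gamma$ lying in a fixed compact subset of $G$. On this set $d$ is locally semiconcave, and almost everywhere
\[
\frac1w\Div\frac{\nabla d}{|\nabla d|}\le-\int_\gamma\frac{(\cL w+w\Ric)(e,e)}{w}\,dt.
\]
Here $t$ is the $\tilde g$-arclength, $e$ is the unit tangent of $\gamma$, and all other quantities refer to $g$.
\end{lemma}

\begin{proof}
Semiconcavity is standard. Let $d$ be twice differentiable at $y$, and let $x\in Z$ be the initial point of $\gamma$. Subtract $\tau g$ from the second fundamental form of the level set of $d$ at $y$, and let $S$ be a smooth hypersurface through $y$, normal to $\gamma$, with the resulting second fundamental form. For every $\tau>0$, $S$ lies in $\{d\ge d(y)\}$ near $y$, so $\gamma$ is a shortest path from $x$ to $S$. Since this also holds for $\tau/2$, there is no focal point of $S$ on $\gamma$, not even at $x$.

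So the $\tilde g$-parallel hypersurfaces of $S$ are smooth along $\gamma$. They move with normal speed $w$. Their mean curvature $H=\Div e$ therefore satisfies $\bd_tH=-\Delta_Sw-(|\nabla^S e|^2+\Ric(e,e))w$, where $\Delta_S$ and $\nabla^S$ are taken along the hypersurfaces. Using $\Delta_Sw=\cL w(e,e)-H\bd_ew$ and $\bd_tw=w\,\bd_ew$, we obtain
\[
\bd_t(H/w)\le-(\cL w+w\Ric)(e,e)/w.
\]

The function $f=d(y)-\dist_{\tilde g}(\cdot,S)$ is smooth near $x$ and has a local maximum on $Z$ there. By transversality, $\bd_\nu f(x)<0$. If $H(x)>0$, then $\cL f(e,e)>0$ at $x$, and hence $\cL(\exp(af))>0$ at $x$ for large $a$. This is impossible, so $H(x)\le0$. Integrate, and let $\tau\to0$.
\end{proof}

\begin{lemma}\label{Lem: Poincare}
Each $y\in M^\circ$ has arbitrarily small neighborhoods $B\subset B'$ with the following property. If $Z$ is weakly minimal in $B'$ and meets $B$, then
\[
\int_B\varphi\le C\int_{B'}|\nabla\varphi|
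\]
for all Lipschitz functions $\varphi\ge0$ vanishing near $Z$. The constant $C$ does not depend on $Z$.
\end{lemma}

\begin{proof}
Choose $w$ satisfying \eqref{Eq: convex} near $y$. Let $d_y$ be the $\tilde g$-distance from $y$, and put $B=\{d_y<r\}$ and $B'=\{d_y<20r\}$. By Lemma \ref{Lem: comparison}, the field $X=\nabla d/|\nabla d|=w\nabla d$ satisfies $\Div X\le C$ almost everywhere in $\{d_y<6r\}\setminus Z$. By semiconcavity, this holds in the sense of distributions. Away from $Z$, the field points outward near the face.

Let $\zeta=(6r-d_y-2d)_+\exp(-ad)$, which is positive on $B$. We have $Xd=1/w$ and $|Xd_y|\le1/w$. So, for large $a$, we get $\Div(\zeta X)\le-c1_B$ off $Z$. Multiply by $\varphi$ and integrate by parts.
\end{proof}

\begin{lemma}\label{Lem: two point}
Let $O$ be open, and let $G=O\cap\{w>0\}$, where $w$ is smooth near the compact set $\ol G\subset M\setminus\cC$. Assume that \eqref{Eq: convex} holds and that $\cL w+w\Ric>0$ on $G$. Let $Z_1,Z_2$ be disjoint and weakly minimal near $\ol G$. Then every path in $G$ from $Z_1$ to $Z_2$ satisfies
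\[
\int\frac{ds}{w}\ \ge\ \frac{1}{\sup_Gw}\ \min_{\ol G\setminus O}\big(\dist(\cdot,Z_1)+\dist(\cdot,Z_2)\big).
\]
\end{lemma}

\begin{proof}
Suppose that the infimum of the left side is smaller. Then nearly minimizing paths stay away from $\ol G\setminus O$. Their $g$-length is bounded below, and $\log w$ has bounded variation along them, so they also stay away from $\{w=0\}$. Hence there is a shortest path.

Let $d_i$ be the $\tilde g$-distance from $Z_i$. The function $d_1+d_2$ has a local minimum at the midpoint $y$ of the path. By Lemma \ref{Lem: comparison}, the mean curvatures $H_i=\Div(\nabla d_i/|\nabla d_i|)$ are at most $-c<0$ almost everywhere near $y$.

By Jensen's lemma \cite[Lemma A.3]{CIL}, there are such points $y_k\to y$ at which $\nabla(d_1+d_2)\to0$ and $\nabla^2(d_1+d_2)\ge-o(1)$. Both Hessians are bounded above, so both are bounded at $y_k$. The two gradients have the same length and become opposite. It follows that $H_1+H_2\ge-o(1)$, which is a contradiction.
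\end{proof}

\subsection{Proofs of the maximum principles}

\begin{proof}[Proof of Theorem \ref{Thm: maximum principle}]
(i) Suppose that $Z$ misses $M^\circ$. It has points outside $\cC$. Choose one whose stratum has the largest possible dimension $k\le n-1$. Near this point, $Z\subset\{x'=0\}$. For $e$ in the interior of $\Omega_0$ and large $C$, the function $\langle e,x'\rangle+C|x'|^2$ violates weak minimality.

So there is a point $y\in Z\cap M^\circ$. If $Z$ were $\mH^n$-null near $y$, there would be cutoff functions $\varphi\to1$ vanishing near $Z$, with $\int|\nabla\varphi|\to0$. This contradicts Lemma \ref{Lem: Poincare}.

(ii) Near each point of a small set $T$, there is a function $\psi$, smooth off $T$, such that
\begin{equation}\label{Eq: polar}
\psi\le C,\qquad\psi\to-\infty\text{ at }T,\qquad\cL\psi\ge-Cg,\qquad\bd_\nu\psi\le C.
\end{equation}
Indeed, if $T$ is a subspace of dimension $k\le n-2$, let $\rho$ be the $g$-distance from $T$, and take $\psi=\log\rho+\rho^{1/2}$. Then
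\[
\cL\log\rho\ge(n-k-2)\rho^{-2}-C\rho^{-1},\qquad\cL\rho^{1/2}\ge\tfrac14\rho^{-3/2}-C\rho^{-1/2}.
\]
Moreover $\bd_\nu\rho=O(\rho)$, because each face contains $T$.

If $T\subset M^\circ$ and $\dim T\le n-7$, work in a small normal or Fermi chart. Choose balls $B_{r_j}(x_j)$ centered on $T$, with $\sum r_j^{n-3}<\infty$, which cover each point of $T$ infinitely often. Take
\[
\psi=-\sum_jr_j^{n-3}\big(|x-x_j|^{3-n}+|x-x_j^*|^{3-n}\big).
\]
Here $x_j^*$ is the reflection of $x_j$ in the face, or $x_j$ itself if there is no face. Then $\cL\psi\ge0$ and $\bd_\nu\psi=0$.

Now suppose that a test function $f$ has a strict local maximum on the closure of $Z$ at a point of $T$. For small $\eps$, the function $f+\eps\psi$ has a local maximum on $Z$ at a nearby point outside $T$. By \eqref{Eq: polar}, it is still a test function there. This is a contradiction.

(iii) First let $T$ be small, and let $Z\subset T$ be the intersection of the two closures. By (i), it suffices to show that $Z$ is weakly minimal. Suppose that $f$ has a strict local maximum $0$ on $Z$ at $y$, with $\cL f>0$ and $\bd_\nu f<0$. On a small ball $O$ around $y$, consider
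\[
w=f+\eta+\eps\psi.
\]
If $O$, $\eta$ and $\eps$ are small, then $w$ is small where it is positive, while $\cL w\ge c$ and $\bd_\nu w\le-c$. The closure of $\{w>0\}$ misses $T$. So Lemma \ref{Lem: two point} applies.

Fix $\eta$ so that $f<-2\eta$ on $Z\cap(\ol O\setminus O)$. The lower bound in Lemma \ref{Lem: two point} is then uniform as $\eps\to0$. On the other hand, there are arbitrarily short paths near $y$ which join $Z_1$ to $Z_2$ and avoid $T$. On any one of them, $w\ge\eta/2$ for small $\eps$. This is a contradiction.

Next let $T$ be a cone point. Choose $b\in(0,n-1]$ with $\Ric_h\ge bh$. For $0<a<1$,
\[
\Ric\ge-(n-1-b+o(1))\rho^{-2},\qquad\cL\rho^a\ge\big(a(n-2+a)-o(1)\big)\rho^{a-2}.
\]
Take $a$ so close to $1$ that $a(n-2+a)>n-1-b$. Then Lemma \ref{Lem: two point} applies to $w=\rho^a-s$ on a small ball. Letting $s\to0$, we see that $\int\rho^{-a}\,ds$ is bounded below on paths from $Z_1$ to $Z_2$. But $\Lambda$ is connected, so any two points with $\rho\le r$ are joined by a path with $\int\rho^{-a}\,ds\le Cr^{1-a}$. Hence $Z_1$ and $Z_2$ do not both accumulate at the cone point.
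\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem: edge}]
For $|z_0|\le1$, put
\[
w_0=\ell(x')+n|x'|^2-|z-z_0|^2\qquad\text{on}\quad O_0=\{|x'|<1,\ |z-z_0|<n+1\}.
\]
In the Euclidean metric, $\cL w_0\ge2$ and $\bd_\nu w_0=\bd_\nu\ell<0$. Also $w_0\le0$ on the edge, and $w_0<0$ on $\{|z-z_0|=n+1\}$. After any sufficiently large dilation of the chart, $g$ is so close to the Euclidean metric that $w_0$ is a test function at every point, and $w_0-s$ satisfies the hypotheses of Lemma \ref{Lem: two point} for all small $s>0$.

Suppose that the dilated $Z_1$ contains a point $(x_0',z_0)$ with $|x_0'|<1$ and $|z_0|\le1$. Then $w_0$ is positive at this point. Its maximum on $Z_1\cap\ol{O_0}$ must therefore be attained on $\{|x'|=1\}$. This proves (i).

For (ii), fix one dilation and take $z_0=0$. Letting $s\to0$ in Lemma \ref{Lem: two point} gives $\int ds/w_0\ge c$ for paths in $\{w_0>0\}$ from $Z_1$ to $Z_2$. Since $r^{-1}w_0(rx)\to\ell(x')$ as $r\to0$, this inequality passes to the blow-up in the stated form.
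\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem: cleaning}]
The sets $Z_j=\ol{O\setminus F_j}$ are weakly minimal. If the conclusion fails, a subsequence converges to a non-empty weakly minimal set. By Theorem \ref{Thm: maximum principle}(i), the limit contains a point $y\in M^\circ$ outside the given finite set. Take $B\subset B'$ from Lemma \ref{Lem: Poincare}, and $B''\supset\supset B'$ with $P(F_j;B'')\to0$.

Fix $j$. For small $t$, the complement of $F_j$ fills a definite fraction of each ball $B_{3t}$ centered on $Z_j$, by Lemma \ref{Lem: sets}(ii). The relative isoperimetric inequality then gives $\vol(F_j\cap B_{3t})\le Ct\,P(F_j;B_{3t})$. Summing over a cover of bounded overlap, we obtain
\[
\vol\big(B'\cap\{0<\dist(\cdot,Z_j)<2t\}\big)\le Ct\,P(F_j;B''),
\]
with $C$ independent of $j$. Apply Lemma \ref{Lem: Poincare} to $\varphi=\min\{1,(t^{-1}\dist(\cdot,Z_j)-1)_+\}$, and let $t\to0$. This gives $\vol(B\setminus Z_j)\le CP(F_j;B'')\to0$. By the density estimate, $B\setminus Z_j$ agrees with $B\cap F_j$ up to a null set. This contradicts $\vol(O\setminus F_j)\to0$.
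\end{proof}

\end{document}
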